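\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BK}{\mathbb K}
\newcommand{\BN}{\mathbb N}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
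\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bt}{\mathbf t}
\newcommand{\ch}{\on{ch}}
\newcommand{\End}{\on{End}}
\newcommand{\hA}{\widehat A}
\newcommand{\hB}{\widehat B}
\newcommand{\hS}{\widehat S}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\oZ}{\mathring Z}

\title[Noncommutative resolutions of twisted zastava]
{Noncommutative resolutions of twisted zastava and Whittaker vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a noncommutative crepant resolution of every twisted zastava
space. The equivariant $K$-groups of these resolutions add up to the universal
Verma module of the quantum group. The Euler form is the Shapovalov form, and
the structure sheaves give the Whittaker vector. In type $A$ our resolution is
derived equivalent to Laumon's. In every other type we prove that no projective
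crepant resolution exists once the degree is large.
\end{abstract}

\maketitle

\section{Introduction}

Braverman and Finkelberg showed that the character of a twisted zastava space
is one particular Shapovalov product. In this paper we recover the whole Verma
module, together with its Shapovalov form, from coherent sheaves on these
spaces.

\subsection{Twisted zastava and Whittaker vectors}
Let $\check\fg$ be a simple complex Lie algebra with simple roots $\alpha_i$,
$i\in I$. We normalize the invariant form so that short roots have square $2$,
and put $d_i=(\alpha_i,\alpha_i)/2$, $q=v^2$, $v_i=v^{d_i}$, $q_i=q^{d_i}$.
For $\alpha=\sum n_i\alpha_i\ge0$ let $Z^\alpha$ be the twisted zastava space
of \cite{BF17}. When $\check\fg$ is simply laced, this is the usual space of
based quasimaps to the flag variety. It is an affine variety of dimension
$2|\alpha|=2\sum n_i$ with an action of a torus $T\times\Gm$. We write $z_i$
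for the simple roots of $T$, put $z^\alpha=\prod z_i^{n_i}$, and regard $q$ as
the coordinate on $\Gm$.

The main theorem of \cite{BF17} (Theorem 4.2 there; the simply laced case is
in \cite{BF14}) says that the characters $\CJ_\alpha=\ch\BC[Z^\alpha]$ satisfy
\begin{equation}\label{E:ferm}
\CJ_\alpha=\sum_{0\le\beta\le\alpha}
\frac{q^{(\beta,\beta)/2}z^\beta}{(q)_{\alpha-\beta}}\,\CJ_\beta,
\qquad (q)_\alpha=\prod_{i\in I}\prod_{s=1}^{n_i}(1-q_i^s).
\end{equation}
By \cite{FFJMM}, it follows that $\CJ_\alpha$ is the Shapovalov square of a
weight component of the Whittaker vector in the universal Verma module over
$U_v(\check\fg)$.

For $\mathfrak{sl}_N$ this has a geometric explanation: $Z^\alpha$ has
Laumon's resolution, and the Verma module is the localized $K$-theory of the
Laumon spaces \cite{BF05}. In \cite[Section 1.4]{BF14} it is asked whether
such a construction exists in general, the obstacle being the lack of a
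resolution like Laumon's. It is also asked there how the geometry sees the
orientation of the Dynkin graph, on which the Whittaker vector depends
\cite{Se}. We answer both questions.

\subsection{Noncommutative resolutions}
Let $B$ be a normal Gorenstein domain. Following \cite{VdB}, a
\emph{noncommutative crepant resolution} of $B$ is an algebra $\End_B(M)$,
with $M\ne0$ reflexive, which has finite global dimension and is a maximal
Cohen--Macaulay $B$-module. In Section \ref{SS:A} we define a graded algebra
$A_\alpha$ by adjoining one generator to the Khovanov--Lauda--Rouquier (KLR)
algebra $R_\alpha$ of $\check\fg$.

\begin{Thm}\label{T:nccr}
For all $\check\fg$ and $\alpha$, the centre of $A_\alpha$ is
$\BC[Z^\alpha]$, and $A_\alpha$ is a noncommutative crepant resolution of
$Z^\alpha$. The number of indecomposable projective $A_\alpha$-modules is the
Kostant partition function of $\alpha$.
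\end{Thm}

\subsection{The universal Verma module}\label{SS:introverma}
Modules over $A_\alpha$ will be finitely generated and graded, with degrees
written as monomials in $v$ and the $z_i$. Let
$\Bbbk=\BQ(v,z_i^{1/2})_{i\in I}$, and let $\CV_\alpha$ be the Grothendieck
group of $A_\alpha$-modules, tensored with $\Bbbk$ over the ring of degree
shifts. It carries the Euler form
$\langle X,Y\rangle=\sum_k(-1)^k\ch\on{Ext}^k(X,Y)$.

In Section \ref{SS:functors} we define exact functors $F_i$, which add a
defect of colour $i$ at the origin, and their right adjoints $E_i$ on the
bounded derived categories. On $\CV=\bigoplus_\alpha\CV_\alpha$ put
\begin{equation}\label{E:gens}
\mathbf k_i|_{\CV_\alpha}=v^{-(\alpha_i,\alpha)}v_i^{-1}z_i^{-1/2},\qquad
\mathbf f_i=[F_i],\qquad
\mathbf e_i=-v_i(v_i-v_i^{-1})^{-2}\,\mathbf k_i^{-1}[E_i].
\end{equation}
A total order on $I$ orients the Dynkin graph. It also determines a projective
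$A_\alpha$-module $\CO_\alpha$ of the smallest possible rank, which plays the
role of the structure sheaf. Put
$\nu_i(\alpha)=\sum_{j<i}n_j(\alpha_i,\alpha_j)$.

\begin{Thm}\label{T:verma}
\textup{(a)} The operators \eqref{E:gens} make $\CV$ the universal Verma
module over $U_v(\check\fg)$.

\textup{(b)} The Euler form is the Shapovalov form, up to a normalizing scalar
on each weight space. Its values on a spanning set of $\CV_\alpha$ are given
by the subtraction-free formula \eqref{E:all}.

\textup{(c)} If $n_i=0$ then $E_i\CO_\alpha=0$. Otherwise
\[
E_i\CO_\alpha\simeq q_i^{-1}z_i^{-1}v^{-(\alpha_i,\alpha)-\nu_i(\alpha)}\,
\CO_{\alpha-\alpha_i}[-2].
\]
Hence $\sum_\alpha[\CO_\alpha]$ is a Whittaker vector for the chosen
orientation. For every order, $\End(\CO_\alpha)=\BC[Z^\alpha]$, and so
$\langle\CO_\alpha,\CO_\alpha\rangle=\CJ_\alpha$.
\end{Thm}

The recursion \eqref{E:ferm} comes from one diagonal entry of \eqref{E:all};
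see Corollary \ref{C:ferm}. The proof does not use the main theorem of
\cite{BF17}.

\subsection{Commutative resolutions}
It is natural to ask whether $A_\alpha$ can be replaced by a smooth variety.
For all degrees at once, this is possible only in type $A$.

\begin{Thm}\label{T:comm}
\textup{(a)} Let $\tZ\to Z^\alpha$ be a projective crepant resolution, for
example Laumon's. There is a vector bundle $\CT$ on $\tZ$ with
$\End(\CT)=A_\alpha$ and no higher self-extensions. The functor
$R\Gamma(\CT\otimes-)$ is an equivalence from $D^b(\on{Coh}\tZ)$ to the
bounded derived category of finitely generated \textup(ungraded\textup)
$A_\alpha$-modules, and it sends $\CO_{\tZ}$ to $\CO_\alpha$.

\textup{(b)} If $\check\fg$ is not of type $A$ and $n_i\ge2$ for all $i$,
then $Z^\alpha$ has no projective crepant resolution.
\end{Thm}

Along the way we show that $Z^\alpha$ has terminal singularities. They were
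known to be canonical \cite[Proposition 3.19]{BF17}.

We prove the commutation relations between $E_i$ and $F_j$ only in
$K$-theory. We also do not compare our functors with the correspondences of
\cite{BF05} under the equivalence of Theorem \ref{T:comm}(a).

\subsection{Earlier work}
The algebra $A_\alpha$ is the positive half of a KLR algebra on a cylinder.
Webster \cite{We} uses cylindrical algebras of this kind to resolve Coulomb
branches. Braverman, Finkelberg and Nakajima \cite[Sections 3, 4]{BFN} relate
zastava to the positive part of a Coulomb branch, and we identify the centre
of $A_\alpha$ by their method of comparison away from codimension two. For
recent work on quantized zastava from that viewpoint see \cite{MW}. The
passage from a monopole formula to \eqref{E:ferm} is explained in
\cite[Section 2]{La}. Our two-term resolution \eqref{E:res} is modelled on the
one of Kang and Kashiwara \cite{KK}. Naisse and Vaz \cite{NV} categorify Verma
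modules by different extensions of KLR algebras. To our knowledge, crepant
resolutions of zastava, commutative or not, have not been constructed before
in general type.

\section{Setup and notations}

\subsection{Root systems and foldings}
Write $\check\fg$ as the folding of a simply laced algebra by a diagram
automorphism $\sigma$ of order $d$, as in \cite[Section 2.1]{BF17}, and let
$\fg'$ be that simply laced algebra. We allow $d=1$. Elements of $I$ are
$\sigma$-orbits of vertices, and $d_i=d$ if the orbit $i$ is a point, while
$d_i=1$ otherwise. Choose representatives $i'\in i$ spanning a connected
subgraph.

Fix a total order on $I$. For adjacent $i<j$ we have
$(\alpha_i,\alpha_j)=-m$ with $m=\max(d_i,d_j)$, and we put
$Q_{ij}(s,t)=s^{m/d_i}-t^{m/d_j}$. For nonadjacent $i<j$ we put $Q_{ij}=1$.

Given $\alpha$, let $n=|\alpha|$. Let $\Omega$ be a set of $n$ labels, with
$n_i$ labels of colour $i$. We write $i(a)$ for the colour of $a\in\Omega$,
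and $\alpha_a=\alpha_{i(a)}$. The group $S_\alpha=\prod S_{n_i}$ acts on
$\Omega$. Put
\[
\sS=\BC[w_a]_{a\in\Omega},\qquad \BK=\on{Frac}\sS,\qquad
\Lambda=\sS^{S_\alpha},\qquad \BA^\alpha=\on{Spec}\Lambda .
\]
For $i(a)<i(b)$ let $f_{ab}=Q_{i(a)i(b)}(w_a,w_b)$.

\subsection{Twisted zastava}\label{SS:Z}
By definition, $Z^\alpha$ is the reduced fixed locus, in a zastava space of
$\fg'$, of the automorphism that combines $\sigma$ with the rotation of the
coordinate $\bt$ by a primitive $d$-th root of unity. We need the following
facts from \cite[Sections 2.4 and 3.1--3.11]{BF17}. The variety $Z^\alpha$ is
irreducible and normal, and $\Gm$ contracts it to a point, the vertex. The map
$Z^\alpha\to\BA^\alpha$ has the factorization property, and its fibres have
pure dimension $n$. The open subset $\oZ^\alpha$ of genuine maps is smooth.
Its complement is the union of the prime divisors $\partial_i$ of quasimaps
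with a defect of colour $i$ (we put $\partial_i=0$ if $n_i=0$). Write
$B=\BC[Z^\alpha]$.

Each vertex of the diagram of $\fg'$ gives a map to an $SL_2$ zastava space,
that is, a pair of polynomials in $\bt$. On $Z^\alpha$ the pair at $i'$ has
the form $U_i(\bt^{d_i})$, $V_i(\bt^{d_i})$, where
$U_i(s)=\prod_{i(a)=i}(s-w_a)$ and $\deg V_i<n_i$. For $a$ of colour $i$ put
$y_a=V_i(w_a)$. Then $w_a$ has weight $q_i$ and $y_a$ has weight
$q_i^{n_i}z_i$. Define $u_a$ by
\[
y_a=u_a\prod_{i(b)>i(a)}f_{ab},
\]
and write $\BK[u]$ for the polynomial ring in all the $u_a$.

\begin{Lem}\label{L:local}
We have $B\subset\BK[u]^{S_\alpha}$. Let $\fp\subset\sS$ be a prime of height
one. Then $B_\fp:=\sS_\fp\otimes_\Lambda B$ is generated over $\sS_\fp$ by

\textup{(a)} all $u_c$, if $\fp$ is not as in \textup{(b)} or \textup{(c)};

\textup{(b)} all $u_c$ and $(u_a-u_b)/(w_a-w_b)$, if $\fp=(w_a-w_b)$ with
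$i(a)=i(b)$;

\textup{(c)} the $u_c$ with $c\ne a$, together with $f_{ab}u_a$ and $u_au_b$,
if $\fp=(f_{ab})$ with $i(a)<i(b)$ adjacent.
\end{Lem}

\begin{proof}
View a general point of $V(\fp)$ as an invariant coloured divisor on the
$\bt$-line. By factorization, \'etale locally over this point, $Z^\alpha$ is
a product. There is one twisted zastava factor for $\bt=0$, and one zastava
factor of $\fg'$ for each nonzero orbit of the rotation. Factorization acts on
the fractions $V_i/U_i$ by taking principal parts. So it multiplies $y_a$ by
the value of a polynomial which depends only on the colour and on the factor,
and which does not vanish there.

Since $\fp$ has height one, all factors have simple degree, except possibly
one factor at a nonzero point whose degree is a sum of two simple coroots. A
factor of simple degree is a plane with coordinates $w,y$; for $\bt=0$ see the
proof of \cite[Proposition 3.7]{BF17}. The factors of dimension four are
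computed in \cite[Section 5]{BDF}. If the two vertices coincide, one adjoins
to $w,y$ the function $(y_a-y_b)/(w_a-w_b)$. If they are adjacent, one adjoins
$y_ay_b$ divided by the difference of the two $\bt$-coordinates, which is
$f_{ab}$ up to a unit. Otherwise nothing is adjoined. By our choice of the
$i'$, the first two possibilities are (b) and (c). It remains to pass from
$y$ to $u$.
\end{proof}

\subsection{KLR algebras}
Let $I^\alpha$ be the set of words $\bi=(i_1,\dots,i_n)$ with
$\sum\alpha_{i_k}=\alpha$. Put
$\sP=\bigoplus_{\bi\in I^\alpha}\BC[x_1,\dots,x_n]e(\bi)$, where the $e(\bi)$
are orthogonal idempotents. Then $\sP^{S_n}=\Lambda$. Let
$\sP_{\rm loc}=\on{Frac}\Lambda\otimes_\Lambda\sP$. The KLR algebra
$R_\alpha$ \cite{KL1,KL2,Ro} is the subalgebra of $\sP_{\rm loc}\rtimes S_n$
generated by $\sP$ and $\psi_1,\dots,\psi_{n-1}$, where
\begin{equation}\label{E:psi}
\psi_ke(\bi)=\begin{cases}
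(x_k-x_{k+1})^{-1}(s_k-1)\,e(\bi),& i_k=i_{k+1},\\
s_k\,Q_{i_ki_{k+1}}(x_k,x_{k+1})\,e(\bi),& i_k<i_{k+1},\\
s_k\,e(\bi),& i_k>i_{k+1}.\end{cases}
\end{equation}
The elements $x_ke(\bi)$ and $\psi_ke(\bi)$ have degrees $q_{i_k}$ and
$v^{-(\alpha_{i_k},\alpha_{i_{k+1}})}$. The relations
$\psi_kx_l=x_{s_k(l)}\psi_k$ and
$\psi_k\psi_{k+1}\psi_k=\psi_{k+1}\psi_k\psi_{k+1}$ hold modulo $\sP$. We use
two theorems about these algebras.

(K1) Send a module $X$ to $\sum_\bi\ch(e(\bi)X)\,\bi$. This map is injective
on the Grothendieck group of finite dimensional graded modules. Summed over
$\alpha$ and tensored with $\BQ(v)$, that group is $U_v^-(\check\fg)$. The
product is the induction $\circ$, and the generators are the one-dimensional
$R_{\alpha_i}$-modules $L(i)$ \cite{KL1,KL2}.

(K2) $R_\alpha$ has finite global dimension \cite{Mc}; see also \cite{Ka}.

Let $\bi_0$ be the nondecreasing word. The algebra $e(\bi_0)R_\alpha e(\bi_0)$
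is a product of nil-Hecke algebras, hence a matrix algebra of size
$|S_\alpha|$ over $\Lambda$. Let $e_0$ be a homogeneous primitive idempotent
in it.

\subsection{The algebra $A_\alpha$}\label{SS:A}
We define $A=A_\alpha$ as the algebra generated by $R_\alpha$ and an element
$\pi$, subject to
\begin{gather*}
\pi\,e(i_1,\dots,i_n)=e(i_n,i_1,\dots,i_{n-1})\,\pi,\qquad
\pi x_k=x_{k+1}\pi\quad(x_{n+1}=x_1),\\
\pi\psi_k=\psi_{k+1}\pi\quad(k\le n-2),\qquad \pi^2\psi_{n-1}=\psi_1\pi^2
\quad(n\ge2).
\end{gather*}
We put $A_0=\BC$. In pictures, $\pi$ carries the last strand around the back
of a cylinder; its inverse is not allowed. We give $\pi e(\bi)$ the degree
$v^{(\alpha_{i_n},\alpha)}z_{i_n}$. The subalgebra $\Lambda$ and the element
$\Pi=\pi^n$ are central, and $R_\alpha=A/A\pi A$.

\subsection{An example}
We have $A_{\alpha_i}=\BC[x_1,\pi]=\BC[Z^{\alpha_i}]$. Now let
$\alpha=\alpha_i+\alpha_j$ with $i<j$ adjacent, and let $a,b$ be the labels.
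Then $Z^\alpha$ is the hypersurface $y_ay_b=c\,f_{ab}$ with $c=u_au_b$; compare
\cite[Sections 2.5, 2.6]{BF17}. This is the product of a line and the
conifold. One finds
\begin{equation}\label{E:conifold}
A_\alpha=\begin{pmatrix}B&B+Bu_a\\ Bf_{ab}+Bu_b&B\end{pmatrix},
\end{equation}
which is the familiar noncommutative resolution of the conifold.

\section{Algebraic properties of $A_\alpha$}

\subsection{Affine permutations and a matrix model}\label{SS:model}
Let $\hS_n$ be the group of bijections $g$ of $\BZ$ with $g(k+n)=g(k)+n$. For
$1\le k\le n$ write $g(k)=\bar g(k)+nm_k$ with $\bar g\in S_n$. We call $m_k$
the \emph{winding number} of the $k$-th strand. Let $t_m$ be the element with
$\bar g=1$, and let $\hS_n^+$ be the set where all $m_k\ge0$. The length of
$g$ is
\[
\ell(g)=\sum_{k<l}\ell_{kl}(g),\qquad
\ell_{kl}(g)=|m_k-m_l+\epsilon_{kl}|,
\]
where $\epsilon_{kl}=1$ if $\bar g(k)>\bar g(l)$, and $\epsilon_{kl}=0$
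otherwise. In a reduced word for $g$, the strands $k$ and $l$ cross
$\ell_{kl}(g)$ times.

Let $\CH=\sP_{\rm loc}\rtimes\hS_n$, where $\hS_n$ acts through $S_n$. Sending
$\pi$ to the shift $k\mapsto k+1$ defines a homomorphism $A\to\CH$. Consider
the free $\BK[u^{\pm1}]$-module with basis $|\tau\rangle$, indexed by
bijections $\tau\colon\{1,\dots,n\}\to\Omega$. Let $e(\bi)$ project onto the
$\tau$ whose word of colours is $\bi$, and put
\[
x_k|\tau\rangle=w_{\tau(k)}|\tau\rangle,\qquad
g|\tau\rangle=\prod_ku_{\tau(k)}^{m_k}\,|\tau\bar g^{-1}\rangle .
\]
This identifies $\BK\otimes_{\on{Frac}\Lambda}\CH$ with
$\on{Mat}_{n!}(\BK[u^{\pm1}])$. The elements of $\CH$ are the matrices that
are invariant under relabelling by $S_\alpha$. The element $\Pi$ acts as the
scalar $\prod u_a$.

Take a reduced word for $g$ in $\pi^{\pm1}$ and the $s_k$, and replace each
$s_k$ by $\psi_k$. By \eqref{E:psi}, the image of the product in $\CH$ is
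\begin{equation}\label{E:triang}
g\,\phi_g+(\text{terms in }g'\sP_{\rm loc}\text{ with }\ell(g')<\ell(g)).
\end{equation}
The lower terms come from deleting crossings of strands of equal colour. On
$|\tau\rangle$, the coefficient $\phi_g$ is a product with one factor each
time a strand $a$ passes a strand $b$ from left to right. This factor is
$(w_b-w_a)^{-1}$, $f_{ab}$ or $1$, according as $i(a)=i(b)$, $i(a)<i(b)$ or
$i(a)>i(b)$. So $\phi_g$ is invertible in $\sP_{\rm loc}$ and does not depend
on the reduced word.

\subsection{Adding a strand}\label{SS:add}
Let $\alpha=\beta+\alpha_i$. Let $e$ (resp.\ $e'$) be the sum of the $e(\bi)$
over the words that end (resp.\ begin) with $i$. Then $\pi e=e'\pi$. Put
\[
\sM=A_\alpha e/A_\alpha\pi e,\qquad \sM'=e'A_\alpha/e'\pi A_\alpha .
\]
We let $R_\beta[x]$ act on $R_\alpha e$ from the right, with $R_\beta$ on the
first $n-1$ strands and $x=x_n$. This action is free, with basis
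$\psi_k\cdots\psi_{n-1}e$, $1\le k\le n$ (for $k=n$ the product is empty).

\begin{Prop}\label{P:basis}
\textup{(a)} This action extends to a right action of $A_\beta[x]$ on $\sM$,
in which the generator $\pi$ of $A_\beta$ acts as $\pi\psi_{n-1}$. The map
$R_\alpha e\otimes_{R_\beta[x]}A_\beta[x]\to\sM$ is bijective.

\textup{(b)} The map $A\to\CH$ is injective. As a right $\sP$-module, $A$ has
a basis $\psi_g$, $g\in\hS_n^+$, where $\psi_g$ comes from a reduced word for
$g$.

\textup{(c)} Let $R_\beta$ act on $\sM'$ from the left through the last $n-1$
strands, $x$ as $x_1$, and $\pi\in A_\beta$ as $\psi_1\pi$. Then
$\sM'=A_\beta[x]\otimes_{R_\beta[x]}e'R_\alpha$.
\end{Prop}

\begin{proof}
Write $\tilde\pi=\pi\psi_{n-1}$. Right multiplication by $R_\beta[x]$
preserves $A\pi e$. So does right multiplication by $\tilde\pi$, because
\begin{equation}\label{E:lift}
\pi\cdot\tilde\pi=\psi_1\pi\cdot\pi .
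\end{equation}
We check the relations of $A_\beta[x]$ modulo $A\pi$. Those between
$\tilde\pi$ and the idempotents, the $x_k$ with $k\le n-2$, or the $\psi_k$
with $k\le n-3$ hold exactly. Since $\pi\sP\subset A\pi$, we have
$\tilde\pi x_{n-1}\equiv x_1\tilde\pi$ and
$\tilde\pi x_n\equiv x_n\tilde\pi$. For $n\ge3$ the same inclusion gives
\[
\tilde\pi^2\psi_{n-2}=\pi^2\psi_{n-2}\psi_{n-1}\psi_{n-2}
\equiv\pi^2\psi_{n-1}\psi_{n-2}\psi_{n-1}=\psi_1\tilde\pi^2 .
\]
So the action exists, and it respects degrees. The image of the map in (a) is
stable under left multiplication by $R_\alpha$. It is also stable under $\pi$,
because $\pi e\equiv0$ and
$\pi\psi_k\cdots\psi_{n-1}=\psi_{k+1}\cdots\psi_{n-1}\tilde\pi$ for $k<n$.
Hence the map is onto.

We define $\psi_g$ by induction on $n$ and on $\sum m_k$. If $m_n>0$, then
$g=g'\pi$ with $g'\in\hS_n^+$, and we put $\psi_g=\psi_{g'}\pi$. If $m_n=0$,
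let $k=g(n)$, and let $g''\in\hS^+_{n-1}$ be obtained by erasing the last
strand. Then $\psi_g$ is $\psi_k\cdots\psi_{n-1}$ times the word $\psi_{g''}$
with $\pi$ replaced by $\tilde\pi$. This word for $g$ has
$\ell(g'')+\sum m_l+n-k=\ell(g)$ crossings, so it is reduced.

By the surjectivity just proved and the same induction, the $\psi_g$ span $A$
over $\sP$. By \eqref{E:triang} their images in $\CH$ are independent. This
proves (b). It also shows that the $\psi_ge$ with $m_n=0$ form a basis of
$\sM$, which completes (a).

The algebra $R_\alpha$ has an anti-involution that reverses the words and
sends $x_k\mapsto x_{n+1-k}$, $\psi_k\mapsto\pm\psi_{n-k}$. The sign is
negative for crossings of equal colours. It extends to $A$ by $\pi\mapsto\pi$,
and it turns (a) into (c). The signs only rescale the generators $\pi e(\bi)$
of $A_\beta$ by an automorphism.
\end{proof}

In particular $\pi$ is not a zero divisor, and we have a projective resolution
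\begin{equation}\label{E:res}
0\to v^{(\alpha_i,\alpha)}z_i\,A_\alpha e'\xrightarrow{\ \cdot\,\pi\ }
A_\alpha e\to\sM\to0 .
\end{equation}

Let $\hA=A[\Pi^{-1}]\subset\CH$. Putting $\psi_{g\pi^{-1}}=\psi_g\pi^{-1}$, we
get a basis $\psi_g$, $g\in\hS_n$, of $\hA$. Let $J=(J_i)_{i\in I}$ be a
collection of intervals in $\BZ$. Let $\hA_J$ consist of the elements whose
matrices involve only monomials $\prod u_a^{m_a}$ with $m_a\in J_{i(a)}$.

\begin{Lem}\label{L:interval}
The $\psi_ge(\bi)$ with $m_k\in J_{i_k}$ for all $k$ form a basis of $\hA_J$
over $\BC[x_1,\dots,x_n]$.
\end{Lem}

\begin{proof}
The strands of colour $i$ in $\psi_ge(\bi)$ form a reduced word in
$\hS_{n_i}$. Deleting crossings among them moves down in the Bruhat order.
Exchanging the endpoints of two strands that cross replaces their winding
numbers by numbers lying between them. So the condition that all winding
numbers lie in $J_i$ is inherited by smaller elements, and the listed elements
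belong to $\hA_J$. They span it by \eqref{E:triang} and induction on length.
\end{proof}

\subsection{The centre}
Let $A_\fp=\sS_\fp\otimes_\Lambda A\subset\on{Mat}_{n!}(\BK[u])$.

\begin{Prop}\label{P:centre}
In cases \textup{(a)} and \textup{(b)} of Lemma \ref{L:local}, $A_\fp$ is a
matrix algebra over $B_\fp$. In case \textup{(c)} it is a block matrix algebra
of the form \eqref{E:conifold}, with $B_\fp$ in place of $B$. The centre of
$A$ is $B$ as a graded algebra, and the traces of elements of $A$ lie in $B$.
\end{Prop}

\begin{proof}
In cases (a) and (c), the algebra $\sS_\fp\otimes\sP$ consists of all diagonal
matrices over $\sS_\fp$. So $A_\fp$ is generated by these and by the
individual entries of the $\psi_k$ and of $\pi$. In case (a) all crossings
have invertible coefficients, and $\pi$ contributes the $u_c$. So
$A_\fp=\on{Mat}(\sS_\fp[u])$.

In case (c), split the $\tau$ into two classes, according to whether $a$
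precedes $b$. Each class is connected by crossings with invertible
coefficients. The entries leading from the first class to the second are
$f_{ab}$ (a crossing) and $u_b$ (from $\pi$), up to units. Those leading back
are $1$ and $u_a$. The other entries of $\pi$ are the $u_c$ with $c\ne a,b$.
This gives \eqref{E:conifold}.

In case (b), put $h=w_a-w_b$. Group the $\tau$ into pairs $\{\tau,\tau'\}$
which differ by exchanging $a$ and $b$. Now $\sS_\fp\otimes\sP$ consists of
the diagonal matrices whose two entries in each pair are congruent modulo $h$.
Let $L$ be the $\sS_\fp$-lattice with basis $\xi_1=|\tau\rangle+|\tau'\rangle$,
$\xi_2=h|\tau'\rangle$, taken over all pairs. The crossing of $a$ with $b$
sends $\xi_1\mapsto0$ and $\xi_2\mapsto\pm\xi_1$. Together with the diagonal
matrices, it generates all endomorphisms of the lattice of that pair. Any
other crossing has its diagonal part in $\sS_\fp\otimes\sP$, and its
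off-diagonal part maps the lattice of one pair isomorphically onto that of
another. These crossings connect all the pairs. Hence
$\sS_\fp\otimes R_\alpha=\End(L)$, and $A_\fp$ is the matrix algebra over the
ring generated by the entries of $\pi$ in a basis of $L$. The identity
\[
u_a|\tau\rangle+u_b|\tau'\rangle=u_a\xi_1+h^{-1}(u_b-u_a)\xi_2
\]
shows that this ring is $B_\fp$.

In all cases the centre of $A_\fp$ is $B_\fp$, and traces lie in $B_\fp$. The
algebra $A$ is free over $\Lambda$, so its centre is the intersection of its
localizations at the height one primes of $\Lambda$. The same holds for $B$,
since $Z^\alpha$ is normal and equidimensional over $\BA^\alpha$. As $\sS$ is
faithfully flat over $\Lambda$, these two subrings of $\BK[u]^{S_\alpha}$
coincide. The claim on traces follows in the same way.

It remains to compare the gradings. Give $|\tau\rangle$ the $v$-exponent
$-\sum(\alpha_{i_k},\alpha_{i_l})$, summed over $k<l$ with $i_k<i_l$, where
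$\bi$ is the word of $\tau$. Then each $\psi_k$ has the prescribed degree. The
operator $\pi$ has the prescribed degree exactly when $u_a$, of colour $i$,
has degree $q_i^{n_i}z_i\,q^{\sum_{j>i}n_j(\alpha_i,\alpha_j)}$. This says
that $y_a$ has degree $q_i^{n_i}z_i$, as in Section \ref{SS:Z}.
\end{proof}

\subsection{The Cohen--Macaulay property}
Let $\hB=B[\Pi^{-1}]$. For $\kappa\in\BZ^I$ let $A(\kappa)=\hA_J$ with
$J_i=[-\kappa_i,\infty)$, and let $B(\kappa)=\hB\cap A(\kappa)$. Thus
$A(0)=A$ and $B(0)=B$. Put
\[
\CR_\kappa=\bigoplus_{p\ge0}B(p\kappa),\qquad
\CN_\kappa=\bigoplus_{p\ge0}A(p\kappa).
\]

\begin{Prop}\label{P:CM}
The algebra $\CR_\kappa$ is finitely generated, and $\CN_\kappa$ is a maximal
Cohen--Macaulay module over it, of dimension $2n+1$. In particular, taking
$\kappa=0$, the algebra $A$ is a finitely generated maximal Cohen--Macaulay
$B$-module.
\end{Prop}

\begin{proof}
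Filter $\hA$ by the length of $g$. By \eqref{E:triang}, this filtration is
multiplicative. In the associated graded algebra, $\psi_g\psi_{g'}$ equals
$\psi_{gg'}$ if the lengths add, and is zero otherwise.

For $\mu\in\BZ^\Omega$ choose $\tau$, with word $\bi$. Let $c_\mu\in\hB$ be
the trace of $\psi_{t_{\mu\circ\tau}}e(\bi)$, divided by the order of the
stabilizer of $\mu$ in $S_\alpha$. Only translations contribute to a trace.
The leading coefficient of a translation depends only on the winding numbers
of the labels, and not on their positions. Hence for every word $\bj$ the
symbol of $c_\mu e(\bj)$ is $\sum_\nu\psi_{t_\nu}e(\bj)$. Here $\nu\in\BZ^n$
runs over the distinct vectors $\mu\circ\tau'$, where $\tau'$ has word $\bj$.
By Lemma \ref{L:interval}, $c_\mu\in B(p\kappa)$ if
$\mu_a\ge-p\kappa_{i(a)}$ for all $a$.

For $g\in\hS_n$ let $\on{inv}(g)$ be the set of pairs $1\le k<l\le n$ with
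$g(k)>g(l)$, that is, with $m_k-m_l+\epsilon_{kl}>0$. Let $C_g\subset\BR^n$ be
the closed chamber defined by $\nu_k\le\nu_l$ whenever $g(k)<g(l)$. The
lengths of $g$ and $t_\nu$ add if and only if
$(\nu_k-\nu_l)(m_k-m_l+\epsilon_{kl})\ge0$ for all $k<l$. In that case
$\on{inv}(gt_\nu)\supset\on{inv}(g)$. Moreover, the lengths add and
$\on{inv}(gt_\nu)=\on{inv}(g)$ if and only if $\nu\in C_g$.

Filter $\on{gr}\CN_\kappa$ further by the size of $\on{inv}(g)$. This finite
filtration is stable under $\Lambda$ and the symbols of the $c_\mu$. Its
subquotients are direct sums of modules indexed by a word $\bi$, a permutation
$\bar g$ and a chamber $C$. To describe such a module, let
\[
\CC=\{(m,p)\in\BR^{n+1}: m\in C,\ p\ge0,\ m_k\ge-p\kappa_{i_k}\},\qquad
\eta_k=\bar g(k)/(n+1).
\]
The module is free over $\BC[x_1,\dots,x_n]$, with basis the points
$(m,p)\in\BZ^{n+1}$ such that $(m+\eta,p)\in\CC$. An element $c_\mu$ of degree
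$p$ acts as the translation by $(\nu,p)$, where $\nu$ is the unique vector as
above that lies in $C$. It acts by zero if there is no such $\nu$. Every
lattice point of $\CC$ occurs in this way.

The cone $\CC$ is pointed and has dimension $n+1$. The span of our basis is a
direct summand of the semigroup algebra of $\CC\cap\frac1{n+1}\BZ^{n+1}$, as a
module over $\BC[\CC\cap\BZ^{n+1}]$. It is therefore finitely generated, and
maximal Cohen--Macaulay by Hochster's theorem \cite{Ho}. (These are the conic
modules of \cite{BG}.)

Choose finitely many $c_\mu$ which give generators of all these semigroups,
and let $\mathcal P$ be the polynomial ring on them over $\Lambda$. We have
shown that $\on{gr}\CN_\kappa$ is a finitely generated Cohen--Macaulay
$\mathcal P$-module of dimension $2n+1$. Grade $\mathcal P$ positively by the
$v$-exponent plus $Np$, with $N\gg0$. The Rees module of the length filtration
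is a finitely generated graded $\mathcal P[\hbar]$-module. Its quotient by the
regular element $\hbar$ is Cohen--Macaulay, so it is Cohen--Macaulay, and so
is its fibre $\CN_\kappa$ at $\hbar=1$. The submodule
$\CR_\kappa\subset\CN_\kappa$ is finite over $\mathcal P$, and $\CN_\kappa$ is
torsion free over it. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:nccr}}
The ring $B$ is Gorenstein by \cite[Proposition 3.19]{BF17}, or by Lemma
\ref{L:div} below. The idempotent $e_0$ has rank one in the matrix model. So
$e_0Ae_0$ is a finite birational extension of the normal ring $B$, whence
$e_0Ae_0=B$.

The map $A\to\End_B(Ae_0)$ is a map of reflexive $B$-modules, by Proposition
\ref{P:CM}. We may therefore test it at the height one primes $\fq$ of
$\sS\otimes_\Lambda B$. Such a prime lies over a prime of $\sS$ of height at
most one. By Proposition \ref{P:centre}, the localization of $A$ at $\fq$ is a
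matrix algebra. In case (c) this holds because the product of the two
off-diagonal entries of \eqref{E:conifold} is the ideal
$(f_{ab},y_a,y_b,u_au_b)$, which has height three. So $A=\End_B(Ae_0)$.

We turn to the global dimension. By Proposition \ref{P:basis}(a), the functor
$\sM\otimes_{A_\beta}-$ is exact. By \eqref{E:res}, it raises projective
dimension by at most one. It sends the $A_\beta$-module $R_\beta$ to the
$A_\alpha$-module $R_\alpha e$, with $\pi$ acting by zero on both. By
induction, $R_\alpha$ has projective dimension at most $n$ over $A$. By (K2),
every $R_\alpha$-module then has finite projective dimension over $A$.

Since $A$ is finite over the positively graded ring $B$, its global dimension
is the projective dimension of its quotient by the graded radical. The
quotient of $A$ by the ideal of the vertex is finite dimensional, and $A\pi A$
is nilpotent in it, having positive $z$-degree. So $A$ and $R_\alpha$ have the
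same graded simple modules, and $A$ has finite global dimension. It also
follows that the indecomposable projective $A$-modules are induced from those
of $R_\alpha$. By (K1), their number is the dimension of the weight space of
$U_v^-(\check\fg)$. \qed

\section{Fermionic formula and Whittaker vectors}

\subsection{Fermionic formula}
Proposition \ref{P:basis}(b) gives the Euler form on the projective modules
$Ae(\bi)$, whose classes span $\CV_\alpha$:
\begin{equation}\label{E:all}
\langle Ae(\bj),Ae(\bi)\rangle=\ch e(\bj)Ae(\bi)=
\sum_{\substack{g\in\hS_n^+\\ \bar g\bi=\bj}}
\frac{\prod_k\bigl(v^{(\alpha_{i_k},\alpha)}z_{i_k}\bigr)^{m_k}
\prod_{k<l}v^{-(\alpha_{i_k},\alpha_{i_l})\ell_{kl}(g)}}
{\prod_k(1-q_{i_k})}.
\end{equation}
For $m\in\BZ^\Omega$ let $S_m\subset S_\alpha$ be its stabilizer. Put
\[
\Delta(m)=-\sum_{\{a,b\}}(\alpha_a,\alpha_b)\,|m_a-m_b|,
\]
where the sum is over unordered pairs of labels.

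\begin{Cor}\label{C:ferm}
The character of $\hB\cap\hA_J$ is
\begin{equation}\label{E:mono}
\sum_{m}v^{\Delta(m)}\prod_a\bigl(v^{(\alpha_a,\alpha)}z_{i(a)}\bigr)^{m_a}\,
\ch\sS^{S_m},
\end{equation}
summed over the $S_\alpha$-orbits of $m$ with $m_a\in J_{i(a)}$. Here we assume
that in each $z$-degree only finitely many $m$ have $\Delta(m)$ below any given
bound. In particular, \eqref{E:ferm} holds.
\end{Cor}

\begin{proof}
By Lemma \ref{L:interval}, the character of $e(\bi_0)\hA_Je(\bi_0)$ is given
by \eqref{E:all} with the winding numbers restricted to $J$. On the other hand
this space consists of the matrices over $\hB\cap\hA_J$. So its character is
$\prod_iW_i(q_i)W_i(q_i^{-1})$ times the one we want, where $W_i$ is the
Poincar\'e polynomial of $S_{n_i}$.

Group the terms by the double cosets $S_\alpha t_mS_\alpha$. For strands of
different colours $\epsilon_{kl}=0$. For the strands of colour $i$, let $t$ be
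the corresponding translation in $\hS_{n_i}$, and let $W_{i,m}$ be the
Poincar\'e polynomial of its stabilizer. The shortest element of its double
coset has length $\ell(t)-\deg W_i+\deg W_{i,m}$. Hence
\[
\sum_{g\in S_{n_i}tS_{n_i}}q_i^{-\ell(g)}
=q_i^{-\ell(t)}\,W_i(q_i)W_i(q_i^{-1})/W_{i,m}(q_i).
\]
Since $\ch\sS^{S_m}=\prod_i(1-q_i)^{-n_i}W_{i,m}(q_i)^{-1}$, we get
\eqref{E:mono}.

Now take $J_i=\BN$ and put $\beta_p=\sum_{m_a\ge p}\alpha_a$, so that
$\beta_0=\alpha$. The exponent of $v$ in \eqref{E:mono} is
$\sum_{a,b}(\alpha_a,\alpha_b)\min(m_a,m_b)=\sum_{p\ge1}(\beta_p,\beta_p)$,
and $\ch\sS^{S_m}=\prod_{p\ge0}(q)_{\beta_p-\beta_{p+1}}^{-1}$. Summing first
over the terms with a given $\beta_1$ yields \eqref{E:ferm}.
\end{proof}

\subsection{The functors $F_i$ and $E_i$}\label{SS:functors}
In the notation of Section \ref{SS:add}, put $\overline\sM=\sM/\sM x$ and
\[
F_iN=\overline\sM\otimes_{A_\beta}N,\qquad
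E_iX=R\on{Hom}_{A_\alpha}(\overline\sM,X).
\]
If $n_i=0$ we put $E_i=0$. By Proposition \ref{P:basis}(a), $F_i$ is exact,
and $F_iN=N\circ L(i)$ as an $R_\alpha$-module. Its right adjoint $E_i$
preserves the bounded derived categories, by Theorem \ref{T:nccr} and the next
lemma.

\begin{Lem}\label{L:E}
For a finitely generated projective $R_\alpha$-module $P$,
\[
E_i(A_\alpha\otimes_{R_\alpha}P)\simeq q_i^{-1}z_i^{-1}v^{-(\alpha_i,\alpha)}
A_\beta\otimes_{R_\beta}(e'P/x_1e'P)\,[-2],
\]
and $e'P/x_1e'P$ is a finitely generated projective $R_\beta$-module.
\end{Lem}

\begin{proof}
By \eqref{E:res}, $R\on{Hom}(\sM,A_\alpha)=z_i^{-1}v^{-(\alpha_i,\alpha)}\sM'[-1]$.
The right action of $A_\beta[x]$ on $\sM$ lifts to the resolution
\eqref{E:res}. By \eqref{E:lift} and the defining relations, the lifts induce
on $\sM'$ the left action of Proposition \ref{P:basis}(c). The element $x$ is
injective on both $\sM$ and $\sM'$. Hence
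\[
R\on{Hom}(\overline\sM,A_\alpha)=
q_i^{-1}z_i^{-1}v^{-(\alpha_i,\alpha)}(\sM'/x\sM')[-2].
\]
Now apply Proposition \ref{P:basis}(c) and tensor with $P$. The last claim
holds because $e'R_\alpha$ is free of finite rank over $R_\beta[x]$.
\end{proof}

\subsection{Proof of Theorem \ref{T:verma}}
(a) By Theorem \ref{T:nccr}, the indecomposable projective modules form a
basis of $\CV_\alpha$. Up to nonzero scalars, the simple modules are the dual
basis under the Euler form. By (K1), the map
$X\mapsto\sum_\bi\ch(e(\bi)X)\,\bi$ is therefore injective on $\CV$, and it
identifies $\CV$ with $\Bbbk\otimes U_v^-(\check\fg)$. Under this
identification $F_i$ is the right multiplication by a generator. So the
$\mathbf f_i$ satisfy the Serre relations, and $\CV$ is a free
$U^-_v$-module generated by $[\BC]\in\CV_0$.

Let $r_i$ (resp.\ $r_i'$) delete the last (resp.\ first) letter of a word if
that letter is $i$, and kill the word otherwise. By \eqref{E:res}, on
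$\CV_\alpha$ we have
\[
E_i=(1-q_i^{-1})\bigl(r_i-v^{-(\alpha_i,\alpha)}z_i^{-1}r_i'\bigr).
\]
The operator $F_j$ inserts the letter $j$ in all possible ways, with a factor
$v^{-(\alpha_j,\alpha_l)}$ for each letter $l$ to its right. So on words of
weight $\beta$
\[
r_iF_j=v^{-(\alpha_i,\alpha_j)}F_jr_i+\delta_{ij},\qquad
r_i'F_j=F_jr_i'+\delta_{ij}v^{-(\alpha_i,\beta)} .
\]
Combining these formulas gives
\[
E_iF_j-v^{-(\alpha_i,\alpha_j)}F_jE_i=\delta_{ij}(1-q_i^{-1})(1-\mathbf k_i^2).
\]
This is the relation
$[\mathbf e_i,\mathbf f_j]=\delta_{ij}(\mathbf k_i-\mathbf k_i^{-1})/(v_i-v_i^{-1})$.
Together with $\mathbf e_i[\BC]=0$, it determines the $\mathbf e_i$. They must
therefore be the operators of the Verma module on whose highest vector
$\mathbf k_i$ acts by $v_i^{-1}z_i^{-1/2}$.

(b) The Euler form is linear in the second argument, and antilinear in the
first with respect to $(v,z)\mapsto(v^{-1},z^{-1})$. We have
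$\langle\BC,\BC\rangle=1$, and by adjunction
\[
\langle\mathbf f_i\xi,\xi'\rangle=
-v_i^{-1}(v_i-v_i^{-1})^2\,\langle\xi,\mathbf k_i\mathbf e_i\xi'\rangle .
\]
Divide the form on $\CV_\alpha$ by
$v^{-(\alpha,\alpha)/2}\prod_i\bigl(-v_i^{-1}z_i^{-1/2}(v_i-v_i^{-1})^2\bigr)^{n_i}$.
Then $\mathbf f_i$ becomes left adjoint to $\mathbf e_i$. This property
characterizes the (sesquilinear) Shapovalov form.

(c) Let $P_\alpha$ be the induction product, taken in increasing order of $i$,
of the projective $R_{n_i\alpha_i}$-modules $\BC[x_1,\dots,x_{n_i}]$. We grade
these so that $1$ has degree zero. Define
$\CO_\alpha=A_\alpha\otimes_{R_\alpha}P_\alpha$. Up to a shift, this is
$Ae_0$, so $\End(\CO_\alpha)=B$. The order used here need not be the one used
in Section 2.1. Indeed, any order gives an idempotent of rank one, and this is
all that was needed to prove $e_0Ae_0=B$.

Only one factor of $P_\alpha$ has colour $i$. So $e'P_\alpha$ is obtained by
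moving the first strand of that factor across all the factors with $j<i$:
\[
e'P_\alpha\simeq v^{-\nu_i(\alpha)}\,\BC[x]\otimes P_{\alpha-\alpha_i}.
\]
Lemma \ref{L:E} now gives the stated isomorphism. Let $v^{\nu_i}$ act on
$\CV_\alpha$ by $v^{\nu_i(\alpha)}$, and put
$\theta=\sum_\alpha[\CO_\alpha]$. Then
\[
\mathbf e_iv^{\nu_i}\theta=-q_i^{-1}z_i^{-1/2}(v_i-v_i^{-1})^{-2}\,\theta,
\qquad \nu_i(\alpha_j)-\nu_j(\alpha_i)=(\alpha_i,\alpha_j)\quad(j<i).
\]
These are the conditions that define a Whittaker vector for the given
orientation \cite{Se,FFJMM}. \qed

\section{Commutative resolutions}

\subsection{Divisors on $Z^\alpha$}
Over the generic point of $\BA^\alpha$, a defect of colour $i$ is a common root
of $U_i$ and $V_i$. So there $\partial_i$ has the equation
$\prod_{i(a)=i}u_a=0$. By Lemma \ref{L:local}, the function $\Pi$ vanishes on
no divisor lying over a divisor of $\BA^\alpha$. Hence
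$\on{div}\Pi=\sum\partial_i$, and $B(\kappa)$ is the space of sections of
$\CO(\sum\kappa_i\partial_i)$.

\begin{Lem}\label{L:div}
The class group of $Z^\alpha$ is generated by the $\partial_i$. The variety
$Z^\alpha$ is Gorenstein, with trivial canonical class and terminal
singularities.
\end{Lem}

\begin{proof}
The generic fibre over $\BA^\alpha$ is an affine space. So the class group is
generated by the prime divisors lying over divisors of $\BA^\alpha$. By Lemma
\ref{L:local} these are principal, except in case (c). For each edge $\{i,j\}$
that case gives two components $D_{ij}$ and $D_{ji}$, where $D_{ij}$ is the
one on which the coordinate $y$ of colour $i$ vanishes. We have
$D_{ij}+D_{ji}\sim0$. The divisor of $\prod_{i(a)=i}y_a$ is
$\partial_i+\sum_jD_{ij}$. Since the Dynkin graph is a tree, induction from
the leaves expresses all $D_{ij}$ through the $\partial_i$.

The form $\prod_adu_a\wedge dw_a$ is $S_\alpha$-invariant. We claim that it
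has neither zeros nor poles on $Z^\alpha$. In case (a) this is clear. In case
(b), put $h=w_a-w_b$. The relative canonical bundle is generated by a form
with the factor $h^{-1}du_a\wedge du_b$, and the canonical bundle of the base
by a form with the factor $h\,dw_a\wedge dw_b$. In case (c) the form is, up to
a unit, $\Pi$ times the logarithmic volume form of the toric variety
$y_ay_b=cf_{ab}$, times $f_{ab}$ and the differentials of the other
coordinates. Since $cf_{ab}$ vanishes to order one on each toric divisor, the
claim holds here too. The ring $B$ is Cohen--Macaulay, being the direct
summand $e_0Ae_0$ of $A$. So it is Gorenstein.

Let $E$ be a divisor over $Z^\alpha$ with centre in the singular locus. Then
$\on{ord}_E\Pi\ge1$, and $E$ does not dominate $\BA^\alpha$. Put
$\omega=\prod_ad\log u_a\wedge dw_a$. The discrepancy of $E$ is
$\on{ord}_E\Pi+\on{ord}_E\omega$. Extend $E$ to a valuation $E'$ of $\BK(u)$.
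Then $1+\on{ord}_{E'}\omega$ is a positive multiple of $1+\on{ord}_E\omega$.
The valuation $E'$ has a centre on $\BA^n\times(\BP^1)^n$. On that variety
$\omega$ has no zeros, and has simple poles along a normal crossing divisor
whose strata all dominate $\BA^n$. The centre of $E'$ is not such a stratum,
so $1+\on{ord}_{E'}\omega>0$. Hence the discrepancy of $E$ is positive.
\end{proof}

Let $\tZ\to Z^\alpha$ be a projective crepant resolution. By the lemma it has
no exceptional divisors, and any ample class on it has the form
$\sum\kappa_i\partial_i$. Hence $\tZ=\on{Proj}\CR_\kappa$, where we may take
this class to be very ample. Laumon's resolution is small \cite{Ku}, so it is
an example.

\subsection{Proof of Theorem \ref{T:comm}(a)}
Let $\CA$ be the sheaf of algebras on $\tZ$ associated with $\CN_\kappa$. The
complement of the irrelevant locus in $\on{Spec}\CR_\kappa$ is a $\Gm$-torsor
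over $\tZ$, so it is smooth. By Proposition \ref{P:CM}, $\CA$ is therefore
locally free. So is its direct summand $\CT=\CA e_0$.

Over the smooth locus of $Z^\alpha$ the resolution is an isomorphism. There
$\CA$ is the sheaf associated with $A$, by Proposition \ref{P:centre}. The
complement of this locus has codimension at least two in both varieties. Hence
$\CA={\mathcal E}nd(\CT)$, $\Gamma(\CA)=A$ and $\Gamma(\CT)=Ae_0$.

Let $\mathfrak m\subset B$ be the ideal of the vertex, and let $Y\subset\tZ$
be the fibre over it. Let $\mathfrak M\subset\CR_\kappa$ be the ideal generated
by $\mathfrak m$ and the irrelevant ideal. Apply local cohomology at
$\mathfrak m$ to the triangle that compares $\CN_\kappa$ with the cohomology of
its sheaf. In degree $p=0$ we obtain an exact sequence
\[
H^k_{\mathfrak m}(A)\to H^k_Y(\tZ,\CA)\to H^{k+1}_{\mathfrak M}(\CN_\kappa)_0 .
\]
By Proposition \ref{P:CM}, both outer terms vanish for $k<2n$. The bundle $\CA$
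is self-dual, and the canonical class of $\tZ$ is trivial. By Grothendieck and
local duality, $H^{2n-k}(\tZ,\CA)$ vanishes at the vertex for $k<2n$. Being
graded, it is then zero. So $\CT$ has no higher self-extensions.

Finally we use \cite[Proposition 2.2]{BK}. Let a smooth irreducible variety be
proper over an affine one and have trivial canonical class. Let $\CA$ be an
Azumaya algebra on it with $H^{>0}(\CA)=0$, such that $\Gamma(\CA)$ has finite
global dimension. Then $R\Gamma$ is an equivalence between the bounded derived
categories of coherent $\CA$-modules and of finitely generated
$\Gamma(\CA)$-modules. This applies by Theorem \ref{T:nccr}. \qed

\subsection{Proof of Theorem \ref{T:comm}(b)}
Suppose that $\tZ=\on{Proj}\CR_\kappa$ is a crepant resolution of $Z^\alpha$.
All $\partial_i$ are Cartier on $\tZ$. Perturbing a large multiple of $\kappa$,
we may assume that the $\kappa_i$ are distinct.

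Let $\beta\le\alpha$. By factorization, a neighbourhood of a point
$(\text{vertex},\phi)$ in $Z^\beta\times\oZ^{\alpha-\beta}$ is \'etale over
$Z^\alpha$, compatibly with the divisors $\partial_i$. So the variety
$\on{Proj}\CR_\kappa$ constructed for $\beta$ is smooth over the vertex. By
$\Gm$-equivariance it is smooth everywhere. From now on all rings refer to
$\beta$.

Let $j$ be the vertex in the support of $\beta$ at which $\kappa_j$ is
smallest. Multiplying by powers of $\Pi$, we may assume $\kappa_j=0$. The
element $1\in B(\kappa)$ defines an affine chart. Its coordinate ring
$\bigcup_pB(p\kappa)$ consists of the elements of $\hB$ that are polynomial in
the $u_a$ of colour $j$. The $z_j$-grading on this ring is nonnegative. Its
part $B^j$ of degree zero is thus the coordinate ring of a $\Gm$-fixed locus,
so it is regular.

We have $B^j=\hB\cap\hA_J$, where $J_j=\{0\}$ and the other $J_i$ are $\BZ$.
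The dimension of $B^j$ is $2|\beta|$ minus the coefficient of $\alpha_j$ in
$\beta$. Twist the $v$-grading by a cocharacter of $T$ so as to remove the
linear term in \eqref{E:mono}. The Hilbert series of $B^j$ becomes
$\sum_mv^{\Delta(m)}\ch\sS^{S_m}$. We now choose $\beta$ so that $B^j$ is
positively graded and is not a polynomial ring, which is a contradiction.

If $\check\fg$ has type $D$ or $E$, take a subgraph $D_4$, and let $j$ be its
vertex with the smallest $\kappa_j$. If there is a multiple edge, let $j,k$ be
its two ends, with $\kappa_j<\kappa_k$. There are four cases. In each of them
$r,r',s,s'$ denote the winding numbers of the labels of colour other than $j$.

\smallskip
(1) $j$ is the centre of $D_4$. Take $\beta=2\alpha_j+\alpha_l+\alpha_{l'}$,
where $l,l'$ are two leaves. Then $\Delta=2|s|+2|s'|$.

(2) $j$ is a leaf of $D_4$, with centre $k$ and other leaves $l,l'$. Take
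$\beta=2\alpha_j+2\alpha_k+\alpha_l+\alpha_{l'}$. Then
\[
\Delta=2|r|+2|r'|-2|r-r'|+|r-s|+|r'-s|+|r-s'|+|r'-s'|\ \ge\ 2|r|+2|r'| .
\]
The value $2$ is attained on $12$ orbits. These are $\pm(1,0;s,s')$ with
$s,s'\in\{0,1\}$, together with $(0,0;\pm1,0)$ and $(0,0;0,\pm1)$.

(3) $\alpha_j$ is short. Take $\beta=2\alpha_j+\alpha_k$. Then $\Delta=2d|r|$.

(4) $\alpha_j$ is long. Take $\beta=2\alpha_j+2\alpha_k$. Then
$\Delta=2d(|r|+|r'|)-2|r-r'|$.

\smallskip
In each case $\Delta$ is proper, and $\Delta(m)\ge2$ for $m\ne0$. Recalling
that $w_a$ has degree $v^{2d_{i(a)}}$, we find the following.
\[
\begin{array}{l|c|l|c}
\text{case}&\dim B^j&\text{Hilbert series}&\text{generators needed}\\ \hline
(1)&6&1+7v^2+\cdots&\ge7\\
(2)&10&1+16v^2+\cdots&\ge16\\
(3),\ d=2&4&1+v^2+5v^4+\cdots&\ge5\\
(3),\ d=3&4&1+v^2+2v^4+5v^6+\cdots&\ge5\\
(4),\ d=2&6&1+3v^2+10v^4+\cdots&\ge7\\
(4),\ d=3&6&1+v^2+4v^4+7v^6+\cdots&\ge7
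\end{array}
\]
In every row the number of generators exceeds the dimension. So $B^j$ is not
regular. \qed

\end{document}
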